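\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cR}{{\cal R}}
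\newcommand{\cU}{{\cal U}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cX}{{\cal X}}

\begin{document}
\title{Quantum Fluctuations and the Lifetime of Spin Helices\\ in the Heisenberg Ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A spin helix is stationary for the Landau--Lifshitz equation, but not for the quantum Heisenberg ferromagnet. We determine when and how it breaks down, for the nearest neighbor model with any fixed spin in dimension $d\le3$, as its wave vector $Q$ tends to zero at a fixed number of windings. The lifetime is asymptotic to an explicit multiple of $|Q|^{-2}\log(1/|Q|)$. At that time the magnetization becomes random on the macroscopic scale. We identify its limiting law, and in one dimension we compute the decay curve in closed form.
\end{abstract}

\section{Introduction}

We consider $N=L^d$ quantum spins of a fixed magnitude $S\in\{1/2,1,3/2,\dots\}$ in dimension $d\le3$. They occupy the periodic lattice $\Lambda=\eps\bZ^d/2\pi\bZ^d$ of spacing $\eps=2\pi/L$ in the torus $\bT=\bR^d/2\pi\bZ^d$, and they interact through the Hamiltonian
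\begin{equation}\label{eq:ham}
H=\sum_{\la xy\ra}\left(S^2-{\bf S}_x\cdot{\bf S}_y\right),
\end{equation}
where the sum is over pairs of nearest neighbors. The model has no small coupling constant, and $\eps$ only fixes the unit of length. We write $\sigma_x={\bf S}_x/S$.

\medskip

The initial state is a helix. Fix $q\in\bZ^d$ with $|q|>1$, let
\[ m_0(x)=(\cos q\cdot x,\ \sin q\cdot x,\ 0), \]
and let $\Omega$ be the normalized product state with $m_0(x)\cdot\sigma_x\,\Omega=\Omega$ for all $x\in\Lambda$. In lattice units its wave vector is $Q=\eps q$. We measure time in units of $(S\eps^2)^{-1}$, and put
\[ \psi_t=e^{-itH/(S\eps^2)}\,\Omega,\qquad \la O\ra_t=\la\psi_t,O\psi_t\ra,\qquad \dot O=\frac{i}{S\eps^2}[H,O]. \]
The macroscopic observables are the averages
\[ M(f)=\frac1N\sum_{x\in\Lambda}f(x)\cdot\sigma_x,\qquad f\in C^\infty(\bT;\bR^3). \]
The quantity measured in experiments is the contrast $\cC_L(t)=\la M(m_0)\ra_t$, which equals one at $t=0$. The problem is to find when and how it decays.

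\medskip

The Heisenberg equations read $\dot\sigma_x=\eps^{-2}\sum_{y\sim x}\sigma_x\times\sigma_y$. Replacing the spins by a smooth field of unit vectors, we obtain the Landau--Lifshitz equation
\begin{equation}\label{eq:LL}
\partial_tm=m\times\Delta m .
\end{equation}
Since $m_0$ is a stationary solution, (\ref{eq:LL}) predicts no decay at all. The solution $m_0$ is unstable, however. Consider the positively oriented frame
\[ e_1(x)=(-\sin q\cdot x,\ \cos q\cdot x,\ 0),\qquad e_2=(0,0,1),\qquad e_3(x)=m_0(x), \]
and write $f^a=e_a\cdot f$. On perturbations orthogonal to $m_0$, the linearization of (\ref{eq:LL}) is
\[ \cL f=-\big((\Delta+|q|^2)f^2\big)\,e_1+(\Delta f^1)\,e_2 . \]
A Fourier mode $k\in\bZ^d$ with $0<|k|<|q|$ grows at the rate $|k|p_k$, where $p_k=(|q|^2-|k|^2)^{1/2}$. Let $\gamma>0$ be the largest of these rates, and let $\Sigma$ be the set of $k$ at which it is attained. The corresponding real eigenspace $\cU$ of $\cL$ consists of the fields
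\begin{equation}\label{eq:zeta}
\zeta(x)=\sum_{k\in\Sigma}\alpha_k\,(p_k\,e_1(x)-|k|\,e_2)\,e^{ik\cdot x},\qquad \alpha_{-k}=\overline{\alpha_k}.
\end{equation}
In the state $\Omega$, each transverse mode has quantum fluctuations of size $(SN)^{-1/2}$. One therefore expects a macroscopic effect at the Ehrenfest time
\begin{equation}\label{eq:tstar}
t_*=\frac1{2\gamma}\log(SN).
\end{equation}

\medskip

The decay of helices has been observed with ultracold atoms by Hild et al.\ \cite{Hild} and by Jepsen et al.\ \cite{Jep}. For chains, \cite{Hild} reports a diffusion-like dependence of the lifetime on $Q$, and compares it with spin wave theory. Babadi, Demler and Knap \cite{BDK} studied the instability in three dimensions with field theoretic approximations. Rodriguez-Nieva, Schuckert, Sels, Knap and Demler \cite{RN} computed the growth rates and argued that quantum fluctuations alone trigger the decay, for every spin. They supported this with phase space simulations. Anisotropic chains are treated numerically in \cite{PZZ,LGWF}, and the free fermion case is analyzed in \cite{PM}. For the interacting model (\ref{eq:ham}), these works rely on numerics or on uncontrolled approximations.

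Rigorous derivations of Landau--Lifshitz equations were given by Moser, Prets and Spitzer \cite{MPS} for Kac interactions, and by Fr\"ohlich, Knowles and Lenzmann \cite{FKL} in the large spin and mean field limits. For the spin $1/2$ chain, classical behavior at long wavelengths is conjectured in \cite{MPP}. A classical limit on bounded time intervals cannot detect the decay of the helix, since the decay occurs exactly when that limit fails. To our knowledge, even the order of magnitude of the lifetime has not been established. Our first theorem determines it, including the term of order one.

\begin{theorem}\label{thm:life}
Let $t_\eta=\inf\{t\ge0:\cC_L(t)\le1-\eta\}$. There are constants $C,\eta_0>0$, depending only on $d$, $S$ and $q$, such that for $0<\eta<\eta_0$
\begin{equation}\label{eq:life}
\limsup_{L\to\infty}\left|\,t_\eta-\frac1{2\gamma}\log\frac{16\,\gamma^2\,SN\,\eta}{|\Sigma|\,|q|^4}\,\right|\le C\sqrt\eta .
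\end{equation}
\end{theorem}

\begin{remark}
In the time units of (\ref{eq:ham}), the lifetime is
\[ \frac{t_\eta}{S\eps^2}=\Big(\frac{|q|^2}{2\gamma}+o(1)\Big)\,\frac{d\,\log(1/|Q|)}{S\,|Q|^2}. \]
The factor $|q|^2/(2\gamma)$ tends to one as $|q|\to\infty$. In particular, nothing happens on the diffusive time scale $|Q|^{-2}$.
\end{remark}

The second theorem describes the decay itself. We write $(f,g)=(2\pi)^{-d}\int_\bT f\cdot g$ and $\|f\|_2^2=(f,f)$. The set
\[ \cB=\{m\in H^1(\bT;\bR^3):\ |m|=1\text{ a.e.},\ \|\nabla m\|_2\le|q|\} \]
is compact in $L^2$. By a weak solution of (\ref{eq:LL}) we mean a continuous curve in $\cB$ such that
\begin{equation}\label{eq:weak}
\frac{\rd}{\rd s}(f,m(s))=-\sum_{\mu=1}^d(\partial_\mu f,\ m(s)\times\partial_\mu m(s))\qquad\text{for all smooth }f.
\end{equation}
We will show that for each $\zeta\in\cU$ there is a unique smooth solution $m^\zeta$ of (\ref{eq:LL}), defined on a maximal interval $(-\infty,s_+(\zeta))$, with $m^\zeta(s)=m_0+e^{\gamma s}\zeta+O(e^{2\gamma s})$ in $C^4$ as $s\to-\infty$.

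\begin{theorem}\label{thm:law}
Every sequence $L\to\infty$ has a subsequence for which there is a random weak solution $m:\bR\to\cB$ with the following properties.
\begin{itemize}
\item[i)] For all smooth $f_1,\dots,f_j$, locally uniformly in $s\in\bR$,
\begin{equation}\label{eq:mom}
\la M(f_1)\cdots M(f_j)\ra_{t_*+s}\ \longrightarrow\ \bE\,\big[(f_1,m(s))\cdots(f_j,m(s))\big].
\end{equation}
\item[ii)] Almost surely, $m(s)=m^\zeta(s)$ for all $s<s_+(\zeta)$, where $\zeta\in\cU$ is random. Its coefficients $\alpha_k$ in (\ref{eq:zeta}) are centered circular complex Gaussians, independent except for the relation $\alpha_{-k}=\overline{\alpha_k}$, with $\bE|\alpha_k|^2=|q|^2/(8\gamma^2)$.
\end{itemize}
If $d=1$, then $s_+(\zeta)=\infty$, and (\ref{eq:mom}) holds without passing to a subsequence.
\end{theorem}

\begin{corollary}\label{cor:1d}
Let $d=1$ and $q\ge2$, and suppose that $\Sigma=\{k,-k\}$ with $k>0$.\footnote{This holds unless $q^2$ is a sum of two consecutive squares.} With $p=p_k$, we have for every $s\in\bR$
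\[ \lim_{L\to\infty}\cC_L(t_*+s)=\int_0^\infty c\Big(\gamma s+\frac12\log\frac{q^6u}{32k^4p^2}\Big)e^{-u}\,\rd u, \]
where
\[ c(\tau)=1-\frac{2k^2}{p^2}\left(\frac{q\cosh\tau}{\sqrt{q^2\cosh^2\tau-p^2}}-1\right). \]
\end{corollary}

\begin{remark}
The state $\psi_t$ is pure. By Theorem \ref{thm:law}, the averages $M(f)$ nevertheless acquire variances of order one, so that $\psi_t$ is a superposition of macroscopically different spin textures. On a ring the collapse is followed by a revival, since $c(0)=(q-k)/(q+k)$ and $c(\pm\infty)=1$.
\end{remark}

\begin{remark}
Two restrictions should be kept in mind. First, the winding vector $q$ is fixed. We do not treat the limit in which $L\to\infty$ is taken before $Q\to0$, where a continuum of unstable modes competes. Second, for $d=2,3$ we do not exclude that $m^\zeta$ blows up, and we do not identify $m$ after a blow-up. At time $s$ this concerns an event of probability at most $C\exp(-e^{-2\gamma s}/C)$, and it does not affect Theorem \ref{thm:life}.
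\end{remark}

Our starting point is the method of Rodnianski and Schlein \cite{RS} for mean field bosons, which builds on work of Hepp \cite{Hepp}. One regards a coherent state as the vacuum, counts the fluctuations around it, and controls their number by a Gronwall argument in which the cubic terms are truncated. Two new difficulties arise here. The interaction is strong, so the number of fluctuations has to be estimated together with their energy (for bosons, compare \cite{BS}). More seriously, a bound $e^{Kt}$ with an unspecified $K$ is useless near $t_*$. We need the exact exponent $2\gamma$, without any loss. This estimate, Theorem \ref{thm:growth}, is the core of the paper.

Random departure from an unstable equilibrium is well understood for diffusions \cite{Ki,Ba} and for some stochastic particle systems \cite{DPPV}. Breakdown of the classical mean field limit at logarithmic times is proved in \cite{HN}, and wave packets of a single particle at the Ehrenfest time are studied in \cite{SVT}. Theorem \ref{thm:law} is a result of this kind for the unitary evolution of a strongly interacting quantum system.

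\medskip

Section \ref{sec:exc} introduces the excitations of the helix and the operator inequalities which control them. Section \ref{sec:before} follows the evolution up to the Ehrenfest time. Section \ref{sec:after} passes through this time and contains the proofs of the results stated above.

\section{Excitations of the helix}\label{sec:exc}

Throughout, $L$ is large. Constants $C$ may depend on $d$, $S$, $q$ and on fixed test functions, but not on $L$ or $t$. We denote the coordinate vectors of $\bR^d$ by $\hat\mu$, and the distance of $z\in\bT$ from the origin by $|z|$. In sums over $\la xy\ra$ we take $y=x+\eps\hat\mu$.

The components $\wt\sigma_x^a=e_a(x)\cdot\sigma_x$ are obtained from those of $\sigma_x$ by conjugation with a product unitary. We put
\[ \delta_x=\wt\sigma_x-(0,0,1),\qquad n_x=-\delta_x^3\ge0,\qquad h_{xy}=1-\sigma_x\cdot\sigma_y,\qquad \wt h_{xy}=1-\wt\sigma_x\cdot\wt\sigma_y . \]
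For $x\ne y$, both $h_{xy}$ and $\wt h_{xy}$ are non-negative. We define the energy, the energy of the excitations, and their density by
\[ \cE=\frac1{N\eps^2}\sum_{\la xy\ra}h_{xy},\qquad \cD=\frac1{N\eps^2}\sum_{\la xy\ra}\wt h_{xy},\qquad \cN=\frac1N\sum_xn_x=1-M(m_0). \]
Thus $\dot O=iNS[\cE,O]$ and $1-\cC_L(t)=\la\cN\ra_t$. We also set
\[ \cK=\cN+\cD+r,\qquad r=\begin{cases}L^{-1}&d=1,\\ L^{-2}\log L&d=2,\\ L^{-2}&d=3.\end{cases} \]
Note that $N^{-1}\le r$ and $r\sqrt N\log N\to0$.

Two elementary facts will be used repeatedly. If $G\ge0$ and $O$ act on a fixed number of spins, and $O$ vanishes on the kernel of $G$, then $O^*O\le C_G\|O\|^2G$. If $\pm O\le G$, then
\begin{equation}\label{eq:CS}
|\la\ph,O\ph'\ra|\le\la\ph,G\ph\ra^{1/2}\la\ph',G\ph'\ra^{1/2}.
\end{equation}

Let $T_{xy}$ be the unitary exchanging the spins $\sigma_x$ and $\sigma_y$, and let $\wt T_{xy}$ be its conjugate exchanging $\wt\sigma_x$ and $\wt\sigma_y$. Part ii) of the next lemma is a standard path comparison (see, e.g., \cite{CGS}).

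\begin{lemma}\label{lm:swap}
\begin{itemize}
\item[i)] If $x\ne y$ and $O$ is self-adjoint with $T_{xy}OT_{xy}=-O$, then
\[ |\la\ph,O\ph\ra|\le C\|h_{xy}^{1/2}\ph\|\,\|O\ph\|. \]
\item[ii)] For every $z\in\Lambda$ we have $N^{-1}\sum_xh_{x,x+z}\le C|z|^2\cE$.
\end{itemize}
The same statements hold for $\wt T$, $\wt h$ and $\cD$.
\end{lemma}

\begin{proof}
The kernel of $h_{xy}$ consists of the states of total spin $2S$, which are symmetric. Hence $\|(1-T_{xy})\ph\|\le C\|h_{xy}^{1/2}\ph\|$. In i), $T_{xy}$ anticommutes with $O$, and so $\la\ph,O\ph\ra={\rm Re}\la(1-T_{xy})\ph,O\ph\ra$.

Part ii) is trivial for $z=0$, since $h_{xx}=-1/S$. Otherwise, join $x$ to $x+z$ by a shortest path $x_0,\dots,x_J$, where $J\le C|z|/\eps$. We have $h_{x,x+z}=U^*h_{x_0x_1}U$, where $U$ is a product of exchanges of consecutive sites of the path. By telescoping $U-1$,
\[ \|h_{x,x+z}^{1/2}\ph\|\le\|h_{x_0x_1}^{1/2}\ph\|+C\|(U-1)\ph\|\le C\sum_{i<J}\|h_{x_ix_{i+1}}^{1/2}\ph\|. \]
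Square this and sum over the translates of the path.
\end{proof}

The following bounds play the role of the usual estimates for creation and annihilation operators.

\begin{lemma}\label{lm:lin}
For $f:\Lambda\to\bR$, let $\delta^a(f)=\sum_xf(x)\delta_x^a$. Then
\begin{equation}\label{eq:lin1}
\delta^a(f)^2\le C\Big(\|f\|_{\ell^1}\sum_x|f(x)|\,n_x+\|f\|_{\ell^2}^2\Big).
\end{equation}
If $O$ is self-adjoint and acts trivially on the spin at $z$, then
\begin{equation}\label{eq:lin2}
|\la\ph,O\delta_z^a\ph\ra|\le C\|n_z^{1/2}\ph\|\,\|O\ph\|.
\end{equation}
\end{lemma}

\begin{proof}
The operator $b_x=\delta_x^1+i\delta_x^2$ vanishes on the kernel of $n_x$, so $b_x^*b_x\le Cn_x$. Also $n_x^2\le2n_x$. Every $\delta^a_x$ is a linear combination of $b_x$, $b_x^*$ and $n_x$. This gives (\ref{eq:lin2}), after moving $b_z^*$ to the left of the scalar product. For $b(f)=\sum f(x)b_x$ and $\delta^3(f)$, the Schwarz inequality gives the first term in (\ref{eq:lin1}). For $b(f)^*$ we use in addition that $[b(f),b(f)^*]=(2/S)\sum f(x)^2\wt\sigma_x^3\le C\|f\|_{\ell^2}^2$.
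\end{proof}

\begin{lemma}\label{lm:bil}
Let $B_{xy}$ be real $3\times3$ matrices of norm at most one, and let $\eta>0$. Then
\begin{equation}\label{eq:bil1}
\pm\frac1N\sum_{\la xy\ra}\delta_x\cdot B_{xy}\delta_y\le\eta\cD+C_\eta(\cN+r).
\end{equation}
If the matrices are antisymmetric, then
\begin{equation}\label{eq:bil2}
\pm\frac1{N\eps}\sum_{\la xy\ra}\delta_x\cdot B_{xy}\delta_y\le\eta\cD+C_\eta\cN.
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be antisymmetric. Then $O=\delta_x\cdot B\delta_y$ is odd under $\wt T_{xy}$. It also annihilates the kernel of $n_x+n_y$. Indeed, the three operators $\delta^a_x$ map the highest weight vector to multiples $c^a$ of one and the same vector, and $\sum B^{ab}c^ac^b=0$. Hence $O^2\le C(n_x+n_y)$, and (\ref{eq:bil2}) follows from Lemma \ref{lm:swap} i).

For (\ref{eq:bil1}) we use a flow, as Jara and Menezes \cite{JM} do for stochastic particle systems. We work in lattice units. It suffices to estimate $I=\sum_xc_x\delta_x^a\delta_{x+\hat\mu}^b$ for fixed $a,b,\mu$ and $|c_x|\le1$. Choose $w$ at random in the box $\{0,\dots,L-2\}^d$, with the uniform distribution $\pi$. Join $0$ to $w$ by a monotone lattice path at bounded distance from the segment $[0,w]$, and let $\phi(e)$ be the probability that the path uses the edge $e=(z,z')$. This can only happen if $w$ lies in a cone of aperture $C/(1+|z|)$. Hence $\phi(e)\le C(1+|z|)^{1-d}$, and
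\[ \sum_e\phi(e)\le CL,\qquad \sum_e\phi(e)^2\le CL^2r. \]
Translate the box by $x+\hat\mu$; it then does not contain $x$. Telescoping along the path and averaging, we find
\[ I=\sum_z\delta^a(f_z)\,\delta_z^b+\sum_{e=(z,z')}\delta^a(f_e)\,(\delta_z^b-\delta_{z'}^b), \]
with $f_z(x)=c_x\pi(z-x-\hat\mu)$ and $f_e(x)=c_x\phi(e-x-\hat\mu)$. The function $f_z$ vanishes at $z$, and $f_e$ vanishes at both ends of $e$. By (\ref{eq:lin1}),
\[ \sum_z\delta^a(f_z)^2\le CN(\cN+N^{-1}),\qquad \sum_e\delta^a(f_e)^2\le CNL^2(\cN+r). \]
We apply (\ref{eq:lin2}) to the first sum in $I$. Each term of the second sum is odd under $\wt T_{zz'}$, so Lemma \ref{lm:swap} i) applies to it. In any normalized state, we obtain
\[ N^{-1}|\la I\ra|\le C\big(\la\cN\ra^{1/2}+\eps L\la\cD\ra^{1/2}\big)\la\cN+r\ra^{1/2}. \]
Since $\eps L=2\pi$, this proves (\ref{eq:bil1}).
\end{proof}

To separate low from high modes we use the Fej\'er kernel
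\[ \kappa_\ell(x)=\sum_{k\in\bZ^d}\prod_\mu(1-|k_\mu|/\ell)_+\,e^{ik\cdot x}\ge0. \]
For $L>\ell$, since $|z|^2\le C\sum_\mu(1-\cos z_\mu)$, it satisfies
\begin{equation}\label{eq:fejer}
\frac1N\sum_{z\in\Lambda}\kappa_\ell(z)=1,\qquad \frac1N\sum_{z\in\Lambda}\kappa_\ell(z)|z|^2\le\frac C\ell .
\end{equation}

\begin{lemma}\label{lm:energy}
Let $E_L=\eps^{-2}\sum_\mu(1-\cos\eps q_\mu)=|q|^2/2+O(\eps^2)$ and $F=\cE-E_L$. Then, for all $t$,
\begin{equation}\label{eq:F}
\la F\ra_t=0,\qquad\|F\psi_t\|\le CN^{-1/2}.
\end{equation}
Moreover, with a constant $C$ independent of $\ell<L$,
\begin{equation}\label{eq:coer}
F\ge\frac12\cD-C(\cN+r),\qquad 2\cN\le\frac C\ell\,\cD+\sum_{a=1}^3\sum_{|k|_\infty<\ell}\Big|\frac1N\sum_xe^{-ik\cdot x}\delta_x^a\Big|^2.
\end{equation}
\end{lemma}

\begin{proof}
For $y=x+\eps\hat\mu$ and $\theta_\mu=\eps q_\mu$, we have
\[ h_{xy}=\wt h_{xy}+(1-\cos\theta_\mu)(\wt\sigma_x^1\wt\sigma_y^1+\wt\sigma_x^3\wt\sigma_y^3)-\sin\theta_\mu\,(\wt\sigma_x^1\wt\sigma_y^3-\wt\sigma_x^3\wt\sigma_y^1). \]
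We insert $\wt\sigma^3=1+\delta^3$. The terms $\delta_x^1-\delta_y^1$ cancel in the sum over edges, and therefore
\[ F=\cD+\frac1{N\eps^2}\sum_{\la xy\ra}\Big((1-\cos\theta_\mu)(\delta_x^1\delta_y^1+\delta_x^3\delta_y^3-n_x-n_y)-\sin\theta_\mu\,(\delta_x^1\delta_y^3-\delta_x^3\delta_y^1)\Big). \]
Lemma \ref{lm:bil} gives the first bound in (\ref{eq:coer}). Only the terms $\delta_x^1\delta_y^1$ contribute to $F\Omega$. They produce vectors orthogonal to each other and to $\Omega$. This proves (\ref{eq:F}) at $t=0$, and $F$ is conserved.

For the second bound in (\ref{eq:coer}), multiply the identity $n_x+n_y=\wt h_{xy}+\delta_x\cdot\delta_y$ by $N^{-2}\kappa_\ell(x-y)$ and sum over all $x,y$. Then use Lemma \ref{lm:swap} ii) and (\ref{eq:fejer}).
\end{proof}

\section{Time evolution up to the Ehrenfest time}\label{sec:before}

The adjoint of $\cL$ is $\cL^*f=(\Delta f^2)\,e_1-((\Delta+|q|^2)f^1)\,e_2$. Its real eigenspace $\cV_\gamma$ for the eigenvalue $\gamma$ consists of the fields
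\begin{equation}\label{eq:Vg}
f=\sum_{k\in\Sigma}c_k\,(|k|\,e_1-p_k\,e_2)\,e^{ik\cdot x},\qquad c_{-k}=\overline{c_k}.
\end{equation}

\begin{theorem}\label{thm:growth}
For all $t\ge0$,
\begin{equation}\label{eq:growth}
\la\cK\ra_t\le C\Big(\frac{e^{2\gamma t}}N+r\,e^{\gamma t}\Big).
\end{equation}
Moreover, for every $f\in\cV_\gamma$ there is a constant $C_f$ such that, for all $s\le0$,
\begin{equation}\label{eq:gauss}
\limsup_{L\to\infty}\Big|\big\la\exp\big(ie^{-\gamma s}M(f)\big)\big\ra_{t_*+s}-e^{-\|f\|_2^2/4}\Big|\le C_f\,e^{\gamma s}.
\end{equation}
\end{theorem}

The proof is given in the next three subsections.

\subsection{Dynamics of the low modes}\label{sub:low}

Let $u_x=\sigma_x-m_0(x)=\sum_a\delta_x^ae_a(x)$, and $X(f)=N^{-1}\sum_xf(x)\cdot u_x$.

\begin{lemma}\label{lm:motion}
For smooth $f$ we have $\dot X(f)=X(\cL^*f)+\cR(f)$, with $\pm\cR(f)\le C\cK$.
\end{lemma}

\begin{proof}
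The lattice Laplacian satisfies $\Delta_\eps m_0=-2E_Lm_0$. The Heisenberg equations therefore give
\[ \dot X(f)=X\big((\Delta_\eps+2E_L)(f\times m_0)\big)+\frac1{N\eps^2}\sum_{\la xy\ra}(f(x)-f(y))\cdot(u_x\times u_y). \]
The matrix with entries $(f(x)-f(y))\cdot(e_a(x)\times e_b(y))$ is the sum of an antisymmetric matrix of size $O(\eps)$ and a matrix of size $O(\eps^2)$. By Lemma \ref{lm:bil}, the last sum lies between $\pm C\cK$. Next,
\begin{equation}\label{eq:adj}
(\Delta+|q|^2)(f\times m_0)=\cL^*f-2(q\cdot\nabla f^2)\,e_3 .
\end{equation}
The component along $e_3$ contributes an operator between $\pm C\cN$. The discretization error is $X(g)$ with $\|g\|_\infty\le C\eps^2$, and $\pm X(g)\le C(\cN+\eps^4)$ by (\ref{eq:lin2}).
\end{proof}

Fix a large integer $\ell_0>|q|$, depending only on $d$, $S$ and $q$. Let $\cV$ be the space of real fields whose three components $f^a$ only contain frequencies $|k|_\infty<\ell_0$. It is invariant under $\cL^*$. On the mode $k$, the eigenvalues of $\cL^*$ are $0$ and $\pm|k|(|q|^2-|k|^2)^{1/2}$. The eigenvalue $\gamma$ is semisimple, and all others have a smaller real part. Hence there is an invariant splitting $\cV=\cV_\gamma\oplus\cV'$, and a number $\gamma'\in(\gamma/2,\gamma)$ which exceeds the real parts of all eigenvalues on $\cV'$.

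We equip $\cV'$ with the scalar product $\int_0^\infty e^{-2\gamma't}(e^{t\cL^*}f,e^{t\cL^*}g)\,\rd t$, keep the $L^2$ product on $\cV_\gamma$, and declare the two summands orthogonal. In this scalar product,
\begin{equation}\label{eq:numrange}
(f,\cL^*f)_\cV\le\gamma\,(f,f)_\cV\quad\text{on }\cV,\qquad (f,\cL^*f)_\cV\le\gamma'(f,f)_\cV\quad\text{on }\cV'.
\end{equation}
Choose an orthonormal basis $(f_j)$ adapted to the splitting, and put
\[ X_j=X(f_j),\qquad\cR_j=\cR(f_j),\qquad Y=\sum_jX_j^2. \]
Then $\|Y\|\le C$ and $\la Y\ra_0\le C/N$. Lemma \ref{lm:motion} and (\ref{eq:numrange}) imply
\begin{equation}\label{eq:Ydot}
\dot Y\le2\gamma Y+\sum_j(X_j\cR_j+\cR_jX_j).
\end{equation}
Since $X(f)^2\le(f,f)_\cV\,Y$ for $f\in\cV$, the last sum in (\ref{eq:coer}), with $\ell=\ell_0$, is at most $CY$. Combining the two bounds in (\ref{eq:coer}), we find for $\ell_0$ and then $C_0$ large enough
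\begin{equation}\label{eq:G}
\cG:=F+C_0(Y+r)\ge\frac14\cK .
\end{equation}

\subsection{Truncation of the cubic terms}

\begin{proof}[Proof of (\ref{eq:growth})]
By (\ref{eq:F}) and (\ref{eq:G}), $\la\cK\ra_t\le C(\la Y\ra_t+r)$. It is thus enough to estimate $\la Y\ra_{t_1}$, and we may assume that $e^{2\gamma t_1}\le N$. For $0\le t\le t_1$ we define
\[ \lambda=e^{-\gamma(t_1-t)},\qquad B=(1+\lambda^{-2}Y)^{-1},\qquad\ph=B\psi_t,\qquad z(t)=\la1-B\ra_t . \]
The operator $1-B$ behaves like $Y/\lambda^2$ below the moving threshold $\lambda^2$, and it saturates above this threshold. From (\ref{eq:Ydot}),
\[ z'(t)=\lambda^{-2}\la\ph,(\dot Y-2\gamma Y)\ph\ra\le2\lambda^{-2}\sum_j|\la X_j\ph,\cR_j\ph\ra|. \]
Since $\pm\cR_j\le C\cG$, (\ref{eq:CS}) yields
\begin{equation}\label{eq:zdot}
z'(t)\le C\lambda^{-1}\Theta,\qquad\Theta=\la\ph,\cG\ph\ra+\lambda^{-2}\sum_j\la X_j\ph,\cG X_j\ph\ra .
\end{equation}
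Now we use $\psi_t=(1+\lambda^{-2}\sum_jX_j^2)\ph$. It gives the identity
\[ {\rm Re}\la\ph,\cG\psi_t\ra=\Theta+\frac1{2\lambda^2}\sum_j\la\ph,[X_j,[X_j,\cG]]\ph\ra . \]
By Lemma \ref{lm:dc} below, and since $\lambda^2\ge1/N$, the last term is bounded in absolute value by $C(1+\Theta)/N$. Hence $\Theta\le2\,{\rm Re}\la\ph,\cG\psi_t\ra+C/N$.

The right side involves the conserved operator $F$ acting directly on $\psi_t$. From (\ref{eq:F}) and $0\le B\le1$, we obtain
\[ |\la\ph,F\psi_t\ra|=|\la(1-B)\psi_t,F\psi_t\ra|\le CN^{-1/2}z^{1/2}. \]
Moreover $\la\ph,Y\psi_t\ra=\lambda^2z$ and $\la\ph,\psi_t\ra\le1$. Inserting these bounds in (\ref{eq:zdot}), we arrive at
\[ z'\le C\big(\lambda z+\lambda^{-1}N^{-1/2}z^{1/2}+\lambda^{-1}r\big). \]
The coefficient of $z$ has a bounded integral, $\int_0^{t_1}\lambda\,\rd t\le1/\gamma$. Also $\int_0^{t_1}\lambda^{-1}\rd t\le e^{\gamma t_1}/\gamma$ and $z(0)\le Ce^{2\gamma t_1}/N$. By Gronwall's lemma, $Z=\max_{[0,t_1]}z$ satisfies
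\[ Z\le C\big(e^{2\gamma t_1}N^{-1}+e^{\gamma t_1}N^{-1/2}Z^{1/2}+r\,e^{\gamma t_1}\big). \]
Therefore $Z\le C(e^{2\gamma t_1}/N+re^{\gamma t_1})$. At time $t_1$ we have $\lambda=1$ and $Y\le(1+\|Y\|)(1-B)$, so that $\la Y\ra_{t_1}\le CZ$.
\end{proof}

\begin{lemma}\label{lm:dc}
For smooth $f$ we have $\pm[X(f),[X(f),\cG]]\le CN^{-2}(1+\cG)$.
\end{lemma}

\begin{proof}
Since
\begin{equation}\label{eq:comm}
[M(f),M(g)]=\frac i{NS}M(f\times g),
\end{equation}
the double commutator with $Y$ has norm $O(N^{-2})$. Let $A_x$ be the matrix of the map $v\mapsto f(x)\times v$. Conjugation with $e^{i\theta X(f)}$ rotates $\sigma_x$ by $\exp(\theta A_x/(NS))$. Differentiating twice in $\theta$, we find
\[ [X(f),[X(f),h_{xy}]]=(NS)^{-2}\,\sigma_x\cdot\big((A_x-A_y)^2-[A_x,A_y]\big)\sigma_y . \]
For neighboring sites, $(A_x-A_y)^2=O(\eps^2)$, while $[A_x,A_y]$ is antisymmetric and $O(\eps)$. By Lemma \ref{lm:swap} i), the right side lies between $\pm CN^{-2}(\eps^2+h_{xy})$. Sum over the edges and use $\cE\le\cG+C$.
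\end{proof}

\subsection{Distribution of the amplified fluctuations}

\begin{proof}[Proof of (\ref{eq:gauss})]
For $f\in\cV_\gamma$ we have $X(f)=M(f)$. Let $\Phi_t=\sqrt{SN}\,e^{-\gamma t}M(f)$, so that $\Phi_{t_*+s}=e^{-\gamma s}M(f)$. By Lemma \ref{lm:motion},
\begin{equation}\label{eq:weyl}
\frac\rd{\rd t}\la e^{i\Phi_t}\ra_t=i\sqrt{SN}\,e^{-\gamma t}\int_0^1\big\la e^{i\theta\Phi_t}\,\cR(f)\,e^{i(1-\theta)\Phi_t}\big\ra_t\,\rd\theta .
\end{equation}
For $|\theta|\le1$ and $t\ge0$, the unitary $W=e^{i\theta\Phi_t}$ is a product of one-site rotations $W_x=1+O(N^{-1/2})$. For neighboring sites, $W_xW_y$ differs by $O(\eps N^{-1/2})$ from a common rotation of $\wt\sigma_x$ and $\wt\sigma_y$, which commutes with $\wt h_{xy}$. For normalized $\ph$, it follows that
\[ \|n_x^{1/2}W\ph\|\le\|n_x^{1/2}\ph\|+CN^{-1/2},\qquad\|\wt h_{xy}^{1/2}W\ph\|\le\|\wt h_{xy}^{1/2}\ph\|+C\eps N^{-1/2}. \]
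Hence $W^*\cK W\le C\cK$. By (\ref{eq:CS}) and (\ref{eq:growth}), the right side of (\ref{eq:weyl}) is at most $C(N^{-1/2}e^{\gamma t}+r\sqrt N)$ in absolute value. Its integral over $[0,t_*+s]$ is bounded by $Ce^{\gamma s}+Cr\sqrt N\log N$.

In the state $\Omega$, the variables $f(x)\cdot\sigma_x$ are independent, bounded and centered, with variances $|f(x)|^2/(2S)$. The central limit theorem gives $\la e^{i\Phi_0}\ra_0\to e^{-\|f\|_2^2/4}$. This completes the proof of Theorem \ref{thm:growth}.
\end{proof}

\subsection{Discussion}

Lemma \ref{lm:motion} with $f=m_0$, combined with the first bound in (\ref{eq:coer}), already gives $\la\cN\ra_t\le Cre^{Kt}$ for some $K$. This keeps the helix intact up to a small fraction of $t_*$, but it does not show that the helix ever decays. The obstruction is the cubic term in (\ref{eq:Ydot}), which is comparable to $Y$ on the part of the state where the excitations are already macroscopic.

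In \cite{RS} the cubic term is switched off on that part, and the truncated dynamics is compared with the true one. We have placed the truncation in the observable instead, and let it move with the unstable flow. The cubic term then has the integrable coefficient $\lambda$, and the exponent is left unchanged. The restriction $d\le3$ is needed because the error $r$ must be small compared with the quantum noise $N^{-1/2}$.

\section{Time evolution beyond the Ehrenfest time}\label{sec:after}

We first deduce the main results from three statements, which are proved in the subsections below. Proposition \ref{prop:limit} produces a random weak solution satisfying (\ref{eq:mom}). Lemma \ref{lm:exist} constructs $m^\zeta$. Lemma \ref{lm:unique} shows that a weak solution which leaves $m_0$ fast enough is one of the $m^\zeta$.

\begin{proof}[Proof of Theorem \ref{thm:law}]
Let $m$ be given by Proposition \ref{prop:limit}. Since $re^{\gamma t_*}\to0$, (\ref{eq:growth}) implies
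\[ \bE\|m(s)-m_0\|_2^2=2\lim_{L\to\infty}\la\cN\ra_{t_*+s}\le Ce^{2\gamma s}. \]
Therefore the hypothesis of Lemma \ref{lm:unique} holds almost surely. It follows that $m=m^\zeta$ on $(-\infty,s_+(\zeta))$, where $\zeta=\lim_{s\to-\infty}e^{-\gamma s}(m(s)-m_0)$.

The operators $M(f)$ are uniformly bounded, so (\ref{eq:mom}) implies the convergence of their characteristic functions. Letting $s\to-\infty$ in (\ref{eq:gauss}), we obtain $\bE\,e^{i(f,\zeta)}=e^{-\|f\|_2^2/4}$ for all $f\in\cV_\gamma$. In the notation of (\ref{eq:zeta}) and (\ref{eq:Vg}),
\begin{equation}\label{eq:pair}
(f,\zeta)=2\gamma\sum_{k\in\Sigma}\overline{c_k}\,\alpha_k,\qquad\|f\|_2^2=|q|^2\sum_{k\in\Sigma}|c_k|^2 .
\end{equation}
This gives the stated law of the $\alpha_k$.

For $d=1$, smooth periodic initial data generate global smooth solutions of (\ref{eq:LL}), see \cite{DW}. Thus $s_+(\zeta)=\infty$, and the limit does not depend on the subsequence.
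\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:life}]
Along a subsequence as in Theorem \ref{thm:law}, $1-\cC_L(t_*+s)$ converges locally uniformly to $D(s)=\frac12\bE\|m(s)-m_0\|_2^2$. We have
\[ \big|\,\|m(s)-m_0\|_2^2-e^{2\gamma s}\|\zeta\|_2^2\,\big|\le Ce^{3\gamma s}\|\zeta\|_2^3 . \]
Indeed, this follows from Lemma \ref{lm:exist} if $e^{\gamma s}\|\zeta\|_2<\rho$, and from $\|m-m_0\|_2\le2$ otherwise. Hence, with $C$ independent of the subsequence,
\[ |D(s)-\beta e^{2\gamma s}|\le Ce^{3\gamma s},\qquad\beta=\frac12\bE\|\zeta\|_2^2=\frac{|\Sigma|\,|q|^4}{16\gamma^2}. \]
Let $s_\eta=(2\gamma)^{-1}\log(\eta/\beta)$. If $C_1$ is large and $\eta$ is small, then $D(s_\eta+C_1\sqrt\eta)>\eta$, whereas $D(s)<\eta$ for all $s\le s_\eta-C_1\sqrt\eta$. By (\ref{eq:growth}), there is also $s_0$ such that $1-\cC_L(t)\le\eta/2$ on $[0,t_*+s_0]$ for all large $L$. Consequently $|t_\eta-t_*-s_\eta|\le C_1\sqrt\eta$ for large $L$ in the subsequence. Since every sequence contains such a subsequence, (\ref{eq:life}) follows.
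\end{proof}

\subsection{The limiting process}

\begin{proposition}\label{prop:limit}
Every sequence $L\to\infty$ has a subsequence along which (\ref{eq:mom}) holds, locally uniformly in $s$, for a random weak solution $m:\bR\to\cB$.
\end{proposition}

We derive a Liouville equation for the limiting distributions and then represent its solution by trajectories, following the strategy of Ammari and Nier \cite{AN} for bosons. The equation is closed by a replacement lemma in the spirit of \cite{GPV}.

By a polynomial $P(m)$ we mean a real polynomial in finitely many variables $(f,m)$, with $f$ smooth. We obtain $\wh P$ by replacing $(f,m)$ with $M(f)$ and symmetrizing the products. By (\ref{eq:comm}), a change of ordering only costs $O(1/N)$ in norm. For $A:\bT\to\bR^3$, with $y=x+\eps\hat\mu$, define
\[ J_\mu(A)=\frac1{N\eps}\sum_xA(x)\cdot(\sigma_x\times\sigma_y),\qquad I_\mu(A)=\frac1N\sum_x(A(x)\cdot\sigma_x)(A(x)\cdot\sigma_y). \]
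The Heisenberg equations and Lemma \ref{lm:swap} i) give
\begin{equation}\label{eq:cur}
\dot M(f)=-\sum_\mu J_\mu(\nabla_\mu^\eps f),\qquad\pm J_\mu(A)\le C\|A\|_\infty(1+\cE),
\end{equation}
where $\nabla_\mu^\eps$ is the forward difference quotient. For smooth $A$, we compare $J_\mu$ and $I_\mu$ with the quadratic polynomials
\[ j_\ell(m)=-\big(\partial_\mu(A\times m_\ell),\,m\big),\qquad i_\ell(m)=\big((A\cdot m_\ell)A,\,m\big),\qquad m_\ell=(2\pi)^{-d}\kappa_\ell*m. \]

\begin{lemma}\label{lm:repl}
There is a constant $C$, independent of $\ell$, such that for $L\ge L_0(\ell,A)$
\[ \pm\big(J_\mu(A)-\wh{j_\ell}\,\big)\le C\ell^{-1/2}(1+\cE),\qquad\pm\big(I_\mu(A)-\wh{i_\ell}\,\big)\le C\ell^{-1/2}(1+\cE). \]
\end{lemma}

\begin{proof}
Let $O_{xz}$ be the self-adjoint part of $A(x)\cdot\big(\sigma_x\times\sigma_y-\sigma_z\times(\sigma_y-\sigma_x)\big)$, where $y=x+\eps\hat\mu$. By (\ref{eq:fejer}) and summation by parts in $x$,
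\[ J_\mu(A)-\wh{j_\ell}=\frac1{N^2\eps}\sum_{x,z}\kappa_\ell(x-z)\,O_{xz}+O_\ell(\eps), \]
with an error estimated in norm. Since $\sigma_x\times\sigma_x=i\sigma_x/S$, we have $O_{xz}=0$ for $z\in\{x,y\}$. For other $z$,
\[ O_{xz}=A(x)\cdot(\sigma_x\times\sigma_y+\sigma_y\times\sigma_z+\sigma_z\times\sigma_x). \]
This operator is odd under $T_{xy}$. We claim that it vanishes on the kernel of $h_{xy}+h_{xz}$. That kernel consists of the states of total spin $3S$, and it is spanned by the products of three equal coherent states, with an arbitrary direction $\omega$. The cyclic sum is unchanged if every $\sigma$ is replaced by $\sigma-\omega$. Each of its three terms then annihilates the product state, as in the proof of (\ref{eq:bil2}). This proves the claim.

Thus $O_{xz}^2\le C(h_{xy}+h_{xz})$. By Lemma \ref{lm:swap}, (\ref{eq:fejer}) and the Schwarz inequality, the expectation of the double sum, with its prefactor, is bounded by
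\[ C\eps^{-1}\la\eps^2\cE\ra^{1/2}\la(\eps^2+\ell^{-1})\cE\ra^{1/2}. \]
This proves the first estimate.

For the second, note that $(A(x)\cdot\sigma_x)(A(x)\cdot(\sigma_y-\sigma_z))$ is odd under $T_{yz}$ when $z\notin\{x,y\}$. Its expectation is therefore bounded by $C\la h_{yz}\ra^{1/2}$. Sum with the weight $N^{-2}\kappa_\ell(x-z)$ and use Lemma \ref{lm:swap} ii) again. The terms with $z\in\{x,y\}$ contribute $O_\ell(1/N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
{\it Step 1. Limiting distributions.} For neighboring sites, $h_{xy}$ commutes with $\sigma_x+\sigma_y$, and so $\|[h_{xy}^{1/2},M(f)]\|\le C\eps/N$. It follows that $M(f)(1+\cE)M(f)\le C(1+\cE)$. Hence, for every fixed product $W$ of operators $M(f)$,
\begin{equation}\label{eq:W}
\la W\psi_t,(1+\cE)W\psi_t\ra\le C .
\end{equation}
By the Leibniz rule, (\ref{eq:CS}), (\ref{eq:cur}) and (\ref{eq:W}), the functions $t\mapsto\la\wh P\ra_t$ are Lipschitz, uniformly in $L$. Since $[F,M(f)]=(iNS)^{-1}\dot M(f)$, the same bounds and (\ref{eq:F}) show that
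\begin{equation}\label{eq:shell}
\la\wh P\psi_t,F\wh P\psi_t\ra=\la\wh P^2\psi_t,F\psi_t\ra+O(N^{-1})=O(N^{-1/2}).
\end{equation}
Polynomials in the Fourier coefficients approximate all others uniformly in $L$. We can therefore choose a subsequence along which $\la\wh P\ra_{t_*+s}$ converges for every $P$, locally uniformly in $s$.

The limits are moments of probability measures. To see this, let $(\omega_x)_{x\in\Lambda}$ be random unit vectors, with joint density proportional to $|\la\otimes_x\omega_x,\psi_t\ra|^2$, where $\otimes_x\omega_x$ is the product of the coherent states with these directions. The upper symbol of ${\bf S}$ is $(S+1)\omega$, see \cite{Lieb}. Thus, at distinct sites, the variables $(1+1/S)\omega_x$ have the same correlations as the operators $\sigma_x$. Extend them to a piecewise constant field on $\bT$. The expectation of $P$ in this random field is $\la\wh P\ra_t+o(1)$. The field lies in the weak-$*$ compact set $\{\|m\|_\infty\le3\}$. We obtain a weakly continuous family of probability measures $\nu_s$ on this set with
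\[ \la\wh P\ra_{t_*+s}\to\int P\,\rd\nu_s . \]

\medskip\noindent
{\it Step 2. The measures $\nu_s$ are supported in $\cB$.} We have $\|M(f)\|\le N^{-1}\sum_x|f(x)|$. Taking high moments, for $f$ in a countable dense set, we find $|m|\le1$ almost surely. Next, average Lemma \ref{lm:swap} ii) against the kernel $\kappa_\ell(\cdot-z_0)$, and let first $L\to\infty$ and then $\ell\to\infty$. This yields
\[ \int\big(1-(m,m(\cdot+z_0))\big)\,\rd\nu_s\le C|z_0|^2\qquad\text{for all }z_0\in\bT. \]
The case $z_0=0$ shows that $|m|=1$ almost surely. Letting $z_0\to0$, we get $\int\|\nabla m\|_2^2\,\rd\nu_s\le C$. In particular, as $\ell\to\infty$, by dominated convergence in $L^1(\nu_s)$,
\begin{equation}\label{eq:jlim}
j_\ell(m)\to(A,m\times\partial_\mu m),\qquad i_\ell(m)\to\|A\cdot m\|_2^2\ge0 .
\end{equation}

It remains to find the sharp bound on the gradient. For every rotation $R$ we have $\sigma_x\cdot R\sigma_y\le1$. We choose $R$ to be the exponential of $v\mapsto-\eps A\times v$. Expanding in $\eps$, and using $\sigma_x\cdot\sigma_y\le1$, we obtain
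\[ h_{xy}\ge\eps A\cdot(\sigma_x\times\sigma_y)+\frac{\eps^2}2(A\cdot\sigma_x)(A\cdot\sigma_y)-\frac{\eps^2}2|A|^2-C\eps^3 . \]
For smooth fields $A_1,\dots,A_d$, it follows that
\[ \cE\ge\sum_\mu\Big(J_\mu(A_\mu)+\frac12I_\mu(A_\mu)-\frac12\|A_\mu\|_2^2\Big)-C\eps . \]
Take the expectation in the vector $\wh P\psi_{t_*+s}$. Use (\ref{eq:shell}) on the left side, and Lemma \ref{lm:repl} with (\ref{eq:W}) on the right side. Letting $L\to\infty$ and then $\ell\to\infty$, we find
\[ \int P^2\,\Big(\sum_\mu\Big((A_\mu,m\times\partial_\mu m)-\frac12\|A_\mu\|_2^2\Big)-\frac{|q|^2}2\Big)\,\rd\nu_s\le0 . \]
Polynomials are dense among the continuous functions of $m$, so the bracket is non-positive almost surely. Optimizing over a countable dense family of $A_\mu$ gives $\|\nabla m\|_2^2=\sum_\mu\|m\times\partial_\mu m\|_2^2\le|q|^2$.

\medskip\noindent
{\it Step 3. The Liouville equation.} Let $b_f(m)=-\sum_\mu(\partial_\mu f,m\times\partial_\mu m)$. This function is continuous on $\cB$, because $L^2$ convergence in $\cB$ implies weak $H^1$ convergence. We differentiate $\la M(f_1)\cdots M(f_j)\ra_t$ by the Leibniz rule. In each term we replace $\dot M(f_i)$ by means of (\ref{eq:cur}) and Lemma \ref{lm:repl}. By (\ref{eq:CS}) and (\ref{eq:W}), the error is $O(\ell^{-1/2})+O(\eps)$. We integrate in time, let $L\to\infty$, and then use (\ref{eq:jlim}). For every polynomial $g$ on $\bR^j$, the result is
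\[ \frac\rd{\rd s}\int g\big((f_1,m),\dots,(f_j,m)\big)\,\rd\nu_s=\sum_{i=1}^j\int\partial_ig\big((f_1,m),\dots,(f_j,m)\big)\,b_{f_i}(m)\,\rd\nu_s . \]
By approximation, the same holds for $g\in C^1$.

\medskip\noindent
{\it Step 4. Trajectories.} We use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}, in the following form. Let $\nu_s$, for $s$ in a compact interval, be a weakly continuous family of probability measures on $\bR^\infty$. Suppose that it solves the continuity equation, tested against smooth cylindrical functions, for a Borel vector field each of whose components is bounded. Then the $\nu_s$ are the time marginals of a probability measure on continuous curves, concentrated on integral curves of the field.

We embed $\cB$ in $\bR^\infty$ by its real Fourier coefficients, and extend the field $(b_f)$ by zero. Since $\cB$ is closed, almost every curve stays in $\cB$. Hence, for each $n$, we obtain a random weak solution on $[-n,n]$ with marginals $\nu_s$. Extend it to $\bR$ by constants. These curves take values in a compact set, and each of their Fourier coefficients is Lipschitz uniformly in $n$. Their laws therefore have a limit point as $n\to\infty$. It has the marginals $\nu_s$, and by the continuity of $b_f$ it is concentrated on weak solutions.
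\end{proof}

\subsection{Solutions emanating from the helix}

The construction of $m^\zeta$ is an instance of the parameterization method \cite{CFL}.

\begin{lemma}\label{lm:exist}
There are $\rho,C>0$ with the following property. For every $\zeta\in\cU$, equation (\ref{eq:LL}) has a smooth solution $m^\zeta$ on the interval $\{s:e^{\gamma s}\|\zeta\|_2<\rho\}$, with $|m^\zeta|=1$, $\|\nabla m^\zeta(s)\|_2=|q|$ and
\[ \|m^\zeta(s)-m_0-e^{\gamma s}\zeta\|_{C^4}\le Ce^{2\gamma s}\|\zeta\|_2^2 . \]
\end{lemma}

\begin{proof}
We write $m=m_0+u$, with $U=(u^1,u^2)$ and $u^3=\sqrt{1-|U|^2}-1$. Both sides of (\ref{eq:LL}) are orthogonal to $m$, and $m\cdot e_3>0$. It is therefore enough to solve the components along $e_1$ and $e_2$. They read
\[ \partial_sU=\cL U+\cQ(U),\qquad\cQ(U)=\big((u\times\Delta u)^1,\ (u\times\Delta u)^2+2q\cdot\nabla u^3\big). \]
In the frame $(e_a)$, the Laplacian is a second order operator with constant coefficients.

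We look for a series $U=\sum_{j\ge1}\sum_kU_{jk}z^je^{ik\cdot x}$ in $z=e^{\gamma s}$. For $n\in\{0,2\}$, let $\cX_n$ be the Banach algebra of such series with the norm $\sum_{j,k}e^{|k|}(1+|k|)^n|U_{jk}|$. On a small ball of $\cX_2$,
\[ \|\cQ(U)-\cQ(U')\|_{\cX_0}\le C\big(\|U\|_{\cX_2}+\|U'\|_{\cX_2}\big)\|U-U'\|_{\cX_2}, \]
and $\cQ(U)$ only contains powers $j\ge2$. Let $\cL_k$ be the $2\times2$ matrix of $\cL$ on the mode $k$. For $j\ge2$, the definition of $\gamma$ implies
\[ \det(j\gamma-\cL_k)=j^2\gamma^2+|k|^2(|k|^2-|q|^2)\ge C^{-1}(j+|k|^2)^2 . \]
Hence $\|(j\gamma-\cL_k)^{-1}\|\le C(j+|k|^2)^{-1}$, and the resolvent recovers the two derivatives lost in $\cQ$. For $\|\zeta\|_2\le\rho$, with $\rho$ small, the equation
\[ U=z\zeta+(\gamma z\partial_z-\cL)^{-1}\cQ(U) \]
has a unique small solution in $\cX_2$, by the contraction principle. It is real, and it is smooth for $|z|<1$. Since $U-z\zeta$ only contains powers $j\ge2$, its $C^4$ norm at the point $z$ is at most $C|z|^2\|\zeta\|_2^2$. General $\zeta$ are reached by a translation in time. Finally, $\|\nabla m\|_2$ is conserved and tends to $|q|$ as $s\to-\infty$.
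\end{proof}

We continue $m^\zeta$ as a smooth solution for as long as possible. The next lemma shows in particular that this continuation is unique. Its proof refines the relative energy argument for weak--strong uniqueness (for Schr\"odinger maps, compare \cite{JS}).

\begin{lemma}\label{lm:unique}
Let $m$ be a weak solution on $(-\infty,s_1)$ such that $e^{-2\gamma's}\|m(s)-m_0\|_2^2$ is integrable near $-\infty$. Then there is $\zeta\in\cU$ such that $m(s)=m^\zeta(s)$ for all $s<\min\{s_1,s_+(\zeta)\}$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $m$. Let $v$ be a smooth solution with $|v|=1$ and $\|\nabla v\|_2=|q|$. We put
\[ w=m-v,\qquad D=\|w\|_2^2+\|\nabla w\|_2^2,\qquad\xi=\Delta v+|q|^2v,\qquad g=(\xi,w). \]
From $v\cdot w=-|w|^2/2$ and $\|\nabla m\|_2\le\|\nabla v\|_2$, we get
\begin{equation}\label{eq:rel}
\|\nabla w\|_2^2\le2g+|q|^2\|w\|_2^2 .
\end{equation}
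For a smooth time-dependent field $f$, (\ref{eq:weak}) gives
\begin{equation}\label{eq:diff}
\frac\rd{\rd s}(f,w)=\big(\partial_sf+\Delta(f\times v)+\Delta v\times f,\ w\big)-\sum_\mu(\partial_\mu f,\ w\times\partial_\mu w).
\end{equation}
The first term vanishes for $f=v$ and for $f=\Delta v$. Therefore
\begin{equation}\label{eq:gdot}
\Big|\frac\rd{\rd s}\|w\|_2^2\Big|\le C\|\nabla v\|_\infty D,\qquad|g'|\le C\|\nabla\xi\|_\infty D .
\end{equation}
By (\ref{eq:rel}), the function $2g+(1+|q|^2)\|w\|_2^2$ dominates $D$, and by (\ref{eq:gdot}) it obeys a Gronwall inequality. Thus, if $w$ vanishes at some time, it vanishes at all later times at which $v$ is smooth. It remains to prove that $m=m^\zeta$ near $-\infty$.

Let $X=((f_j,w))_j$, with the basis of Section \ref{sub:low}. The frequencies $|k|_\infty\ge\ell_0$ of the components $w^a$ contribute at most $C\ell_0^{-2}D$ to $\|w\|_2^2$, with $C$ depending only on $q$. We may suppose that $\ell_0$ was chosen large enough to absorb this term. Then (\ref{eq:rel}) implies
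\begin{equation}\label{eq:D}
D\le C(|X|^2+|g|).
\end{equation}

We first choose $v=m_0$, and mark the corresponding quantities with the index $0$. In this case $\xi=0$ and $g_0=0$. By (\ref{eq:rel}), $e^{-2\gamma's}D_0$ is integrable near $-\infty$, and so is $e^{-\gamma s}D_0$. By (\ref{eq:diff}), (\ref{eq:adj}) and $e_3\cdot w_0=-|w_0|^2/2$, we have
\[ \frac\rd{\rd s}(f,w_0)=(\cL^*f,w_0)+O(D_0)\qquad\text{for }f\in\cV. \]
For $f\in\cV_\gamma$, it follows that $e^{-\gamma s}(f,w_0(s))$ has a limit as $s\to-\infty$. By (\ref{eq:pair}), this limit is $(f,\zeta)$ for a unique $\zeta\in\cU$.

Let $X_0^\flat$ be the part of $X_0$ which corresponds to $\cV'$. By (\ref{eq:numrange}), $|X_0^\flat|'\le\gamma'|X_0^\flat|+CD_0$. Moreover $e^{-\gamma's}|X_0^\flat|\to0$ along some sequence $s\to-\infty$. Hence
\[ |X_0^\flat(s)|\le C\int_{-\infty}^se^{\gamma(s-\tau)}D_0(\tau)\,\rd\tau=o(e^{\gamma s}). \]
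Since $\cL\zeta=\gamma\zeta$, the field $\zeta$ is $L^2$-orthogonal to $\cV'=(\cL^*-\gamma)\cV'$. We conclude that $(f,w_0)=e^{\gamma s}(f,\zeta)+o(e^{\gamma s})$ for all $f\in\cV$. By (\ref{eq:D}), $D_0\le Ce^{2\gamma s}$.

Now we choose $v=m^\zeta$. By what we have just shown and by Lemma \ref{lm:exist}, as $s\to-\infty$,
\[ |X|=o(e^{\gamma s}),\qquad D\le Ce^{2\gamma s},\qquad\|v-m_0\|_{C^4}+\|\xi\|_{C^1}\le Ce^{\gamma s}. \]
In particular $\Xi(s)=\sup_{\tau\le s}e^{-2\gamma\tau}D(\tau)$ is finite. Since $g\to0$ at $-\infty$, (\ref{eq:gdot}) gives $|g(s)|\le Ce^{3\gamma s}\,\Xi(s)$. In (\ref{eq:diff}) we replace $v$ by $m_0$, and we use (\ref{eq:adj}) together with $e_3\cdot w=-|w|^2/2+O(e^{\gamma s}|w|)$. By (\ref{eq:numrange}), we find
\[ |X|'\le\gamma|X|+C\big(e^{\gamma s}D^{1/2}+D\big)\le\gamma|X|+Ce^{2\gamma s}\,\Xi^{1/2}. \]
Since $|X|=o(e^{\gamma s})$, integration from $-\infty$ yields $|X(s)|\le Ce^{2\gamma s}\,\Xi(s)^{1/2}$. Inserting both bounds in (\ref{eq:D}), we obtain $\Xi(s)\le Ce^{\gamma s}\,\Xi(s)$. Thus $\Xi(s)=0$ for sufficiently negative $s$.
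\end{proof}

\subsection{The decay curve in one dimension}

The solution below is a B\"acklund transform of the helix. It is the analogue for (\ref{eq:LL}) of the breather of Akhmediev and Korneev \cite{AK}.

\begin{proof}[Proof of Corollary \ref{cor:1d}]
Let $\theta=kx+\theta_0$ and $\tau=\gamma s+\tau_0$, and recall that $k^2+p^2=q^2$ and $\gamma=kp$. The field
\[ n=\frac{(q\cos\theta-p\cosh\tau)\,e_1-k\sinh\tau\,e_2+k\sin\theta\,e_3}{q\cosh\tau-p\cos\theta} \]
has unit length. Differentiation gives
\[ \partial_xn=p\,(e_3-n^3n),\qquad\partial_sn=pq\,(n^2n-e_2)-p^2\,e_3\times n, \]
where $n^a=e_a\cdot n$. Define $m=e_3-2n^3n=-e_3+(2/p)\,\partial_xn$. If $R$ denotes the reflection in the plane orthogonal to $n$, then $m=Re_3$ and $\partial_xm=R(qe_1+2pn-2pn^3e_3)$. Hence
\[ m\times\partial_xm=-R(qe_2+2p\,e_3\times n)=qe_2+(2/p)\,\partial_sn . \]
Differentiating in $x$, we see that $m$ solves (\ref{eq:LL}). As $s\to-\infty$,
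\[ m=m_0+\frac{4k}{q^2}\,e^\tau\sin\theta\,(pe_1-ke_2)+O(e^{2\tau}) \]
in $C^4$. By Lemma \ref{lm:unique}, $m=m^\zeta$, where $e^{\tau_0}=q^2|\alpha_k|/(2k)$ and $\theta_0$ is determined by the phase of $\alpha_k$. An integration by parts gives
\[ (m_0,m)=1-\frac{k^2}\pi\int_0^{2\pi}\frac{\sin^2\theta\,\rd\theta}{(q\cosh\tau-p\cos\theta)^2}=1-\frac{k^2}{\pi p}\int_0^{2\pi}\frac{\cos\theta\,\rd\theta}{q\cosh\tau-p\cos\theta}=c(\tau). \]
By Theorem \ref{thm:law}, the variable $u=8\gamma^2|\alpha_k|^2/q^2$ is exponentially distributed with mean one. Since $e^{2\tau_0}=q^6u/(32k^4p^2)$, the corollary follows from (\ref{eq:mom}) with $j=1$ and $f_1=m_0$.
\end{proof}

\end{document}
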